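\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=1.25in,vmargin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand\Z{\mathbb{Z}}
\newcommand\C{\mathbb{C}}
\newcommand\F{\mathbb{F}}
\newcommand\cX{\mathcal{X}}
\newcommand\cM{\mathcal{M}}
\newcommand\cE{\mathcal{E}}
\newcommand\tM{\widetilde{\mathcal{M}}}
\newcommand\hV{\hat V}
\newcommand\hmu{\hat\mu}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Poly}{Poly}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\re}{Re}
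\DeclareMathOperator{\im}{Im}

\title{Stability in the homology of truncated braid groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The truncated braid group $B_n(p)$ is the quotient of the braid group by the $p$-th powers of its standard generators. For $p\geq3$, Coxeter showed that it is infinite once $n$ is large. We prove that its integral homology stabilizes in a range of slope $1-1/\ell$, where $\ell$ is the least prime factor of $p$. We calculate its rational homology for all $n$ and $p$. For $p\geq6$ we calculate its homology over every field, which shows that our range is optimal. We also prove representation stability for the pure subgroups. The proofs use a classifying space made of polynomials with roots of bounded multiplicity. We show that this space is aspherical using the Weil--Petersson geometry of cone spheres.
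\end{abstract}

\section{Introduction}

\paragraph{Truncated braid groups.}
Let $B_n$ be the braid group, with standard generators $\sigma_1,\ldots,\sigma_{n-1}$. The {\em truncated braid group} $B_n(p)$ is obtained by adding the relations $\sigma_i^p=1$. These groups lie between the symmetric groups $S_n=B_n(2)$ and the braid groups themselves. At both extremes the homology is classical. Nakaoka \cite{Nakaoka} proved that the homology of $S_n$ stabilizes, Arnold \cite{ArnoldInv} proved the same for $B_n$, and Fuks \cite{Fuks} and Cohen \cite{Cohen} calculated the homology of $B_n$.

From now on $p\geq3$. Set
\[
a=\frac12-\frac1p\qquad\text{and}\qquad k=\lceil1/a\rceil.
\]
Thus $k=6,4,4$ for $p=3,4,5$, and $k=3$ for $p\geq6$. Coxeter \cite{Coxeter} proved that $B_n(p)$ is finite exactly when $n<k$. The infinite groups are well understood for $n=3$, where they are central extensions of triangle groups; see Goldman \cite{Goldman} and Dlugie--Saffat \cite{DlugieSaffat}. For large $n$ much less is known. To our knowledge, homological stability was not known for any $p\geq3$, even rationally.

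\paragraph{Main theorem.}
We prove stability for every $p$. Relative homology below refers to the mapping cone of the homomorphism $B_n(p)\to B_{n+1}(p)$ that adds a strand.

\begin{maintheorem}\label{thm:stability}
Let $\ell$ be the least prime factor of $p$. Then
\[
\HH_i(B_{n+1}(p),B_n(p);\Z)=0\qquad\text{for }i\leq(1-1/\ell)\,n.
\]
Hence $\HH_i(B_n(p);\Z)\to\HH_i(B_{n+1}(p);\Z)$ is surjective for $n\geq\frac{\ell}{\ell-1}i$ and bijective for $n\geq\frac{\ell}{\ell-1}(i+1)$.
\end{maintheorem}

\paragraph{Calculations.}
The order of $B_{k-1}(p)$ is $155520$, $96$, $600$ for $p=3,4,5$, and is $p$ for $p\geq6$. Away from the primes dividing it, the homology is as follows. Write $\F^{\pm}$ for the sign representation of a braid group over a field $\F$.

\begin{maintheorem}\label{thm:tame}
If $|B_{k-1}(p)|$ is invertible in $\F$, then
\[
\HH_i(B_n(p);\F)\cong\bigoplus_{0\leq j\leq n/k}\HH_{i-(2k-3)j}(B_j;\F^{\pm}).
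\]
In particular, every infinite $B_n(p)$ has the rational homology of $S^{2k-3}$.
\end{maintheorem}

For $p\geq6$ we can treat the remaining primes. Let $B_{m,j}<B_{m+j}$ be the preimage of $S_m\times S_j$. Let $W$ be the graded $\F$-vector space with one basis element in each degree $d\geq2$. The group $B_{m,j}$ acts on $W^{\otimes j}$ through $S_j$, with the usual signs.

\begin{maintheorem}\label{thm:wild}
Assume that $p\geq6$ and that the characteristic of $\F$ divides $p$. Then, with the total grading on the right,
\[
\HH_*(B_n(p);\F)\cong\bigoplus_{m+2j=n}\HH_*(B_{m,j};W^{\otimes j}).
\]
For $n\gg i$ we have $\HH_i(B_n(p);\F)\cong\HH_i(\Omega^2_0(S^2\vee S^4\vee S^5\vee S^6\vee\cdots);\F)$. Moreover, if $n\equiv1\pmod{2\ell}$, then the relative group in Theorem \ref{thm:stability} is nonzero for the least integer $i>(1-1/\ell)n$.
\end{maintheorem}

\begin{remark}
Cohen \cite{Cohen} gives explicit bases for the right hand sides of Theorems \ref{thm:tame} and \ref{thm:wild}. For $p=3,4,5$ we do not calculate the homology at the primes dividing $|B_{k-1}(p)|$, and we do not claim that our range is optimal.
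\end{remark}

\paragraph{Representation stability.}
For even $p$, let $P_n(p)$ be the kernel of $B_n(p)\to S_n$. Its abelianization grows with $n$, so its homology does not stabilize. As a representation of $S_n$, however, it has the following uniform description.

\begin{maintheorem}\label{thm:pure}
Let $p$ be even, and take coefficients in $\Z$ or in a field. There are representations $W_{i,j}$ of $S_j$ such that for all $n$,
\[
\HH_i(P_n(p))\cong\bigoplus_{j\leq\min(2i,n)}\Ind_{S_j\times S_{n-j}}^{S_n}W_{i,j}\boxtimes\mathrm{triv},
\]
compatibly with adding strands.
\end{maintheorem}

\noindent
Over a field, sequences of this form are centrally stable in the sense of Putman \cite[\S1]{Putman}.

\paragraph{A classifying space.}
The space of monic polynomials with distinct roots is a classifying space for $B_n$. To kill $\sigma_i^p$, we allow two roots to collide and record the collision as an orbifold point of order $p$. We also allow any $j$ roots to collide as long as $B_j(p)$ is finite. Call the resulting orbifold $\cX_n$. The four theorems above rest on the following.

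\begin{theorem}\label{thm:aspherical}
The universal cover of $\cX_n$ is a contractible manifold. Hence the classifying space of $\cX_n$ is a $K(B_n(p),1)$.
\end{theorem}

\noindent
Given this, we study homology by stratifying $\cX_n$ according to the multiplicities of the roots. This method goes back to Arnold \cite{ArnoldInv}. Kupers--Miller \cite{KupersMiller} proved stability for a general class of spaces of this kind.

\paragraph{Weil--Petersson geometry.}
Put a cone point of angle $2\pi(1-a)$ at each root. When $1<na<2$, there is a flat cone metric of finite area whose angle at $\infty$ is less than $2\pi$. This gives the complex hyperbolic structures of Deligne--Mostow \cite{DeligneMostow} and Thurston \cite{Thurston}. That construction only covers boundedly many $n$, so we use hyperbolic cone metrics and their Weil--Petersson metric instead. The moduli space involved is an open part of a Hassett space \cite{Hassett}, modulo $S_n$.

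Three things must be proved. First, the metric has nonpositive curvature. The curvature formula of Tromba \cite{Tromba} and Wolpert \cite{WolpertChern} was extended to cone angles less than $\pi$ by Schumacher--Trapani \cite{ST}, but our angles exceed $\pi$. Second, the metric extends over the collisions. Third, although it is incomplete, families of geodesics cannot escape to its boundary. The reason is that a geodesic passing near the boundary must twist a great deal. For Teichm\"uller space this phenomenon is due to Wolpert \cite{WolpertCompletion}, building on Masur's expansion of the metric \cite{Masur}. For $p=3,4,6$ there is an additional degeneration, in which the surface develops a flat cap.

\paragraph{Outline of paper.}
We construct $\cX_n$ in \S\ref{sec:orbifold}. In \S\ref{sec:homology} we deduce Theorems \ref{thm:stability}--\ref{thm:pure} from Theorem \ref{thm:aspherical}. The local geometry of the Weil--Petersson metric is in \S\ref{sec:wp}. In \S\ref{sec:aspherical} we prove Theorem \ref{thm:aspherical}, assuming a proposition about geodesics near the boundary. That proposition is proved in \S\ref{sec:estimates}.

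\section{The orbifold of polynomials}\label{sec:orbifold}

\paragraph{Charts.}
For $U\subset\C$ open, let $\Poly_n^{<r}(U)$ be the space of monic polynomials of degree $n$ whose roots lie in $U$ and have multiplicity less than $r$.

For $j<k$, the group $B_j(p)$ is a finite complex reflection group on $\C^{j-1}$ \cite{Coxeter}. By Orlik--Solomon \cite{OrlikSolomon}, the quotient can be identified with the space of monic polynomials of degree $j$ with root sum zero, so that the quotient map is branched exactly over the discriminant. The branching order is $p$.

Near a polynomial with roots of multiplicities $j_1,\ldots,j_s<k$, factorization therefore gives a chart on $\Poly_n^{<k}(\C)$ modeled on $\prod(\C\times\C^{j_\alpha-1})$, with group $\prod B_{j_\alpha}(p)$. These charts are compatible, since each is locally the universal cover with branching order $p$ along the discriminant. They define the orbifold $\cX_n$. In a chart, the preimage of the discriminant is a union of hyperplanes, the {\em mirrors}. The excluded polynomials have complex codimension at least $2$, so $\pi_1(\cX_n)=B_n(p)$.

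For $n<k$ the universal cover of $\cX_n$ is $\C^n$. For $n\geq k$, the affine group of $\C$ acts on $\cX_n$ with finite stabilizers. Let $\cM_n$ be the quotient orbifold. The universal cover of the affine group is contractible, so it suffices to prove Theorem \ref{thm:aspherical} with $\cM_n$ in place of $\cX_n$.

\paragraph{Periods.}
Let $(z_i)_{i\in S}$ be $m\geq2$ distinct points and let $P_S=\prod(x-z_i)$. A {\em period} is a local holomorphic function $w$ of the $z_i$ whose partial derivatives satisfy
\begin{equation}\label{eq:lauricella}
\textstyle\sum_i w_i=0,\qquad(z_i-z_j)\,w_{ij}=a\,(w_i-w_j).
\end{equation}
We use the following facts from \cite[\S1]{Looijenga}. Every covector with $\sum w_i=0$ is the differential of a period, unique up to a constant. The integrals $\int_{z_i}^{z_j}P_S^{-a}dx$ are periods, homogeneous of degree $1-ma$. They provide local coordinates on configurations modulo translations, or modulo affine maps if $ma=1$. This last statement also holds for unequal exponents in $(0,1)$.

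If $ma=1$, then \eqref{eq:lauricella} shows that $\sum z_iw_i$ is constant, and we call $w$ {\em admissible} if this constant is zero. If $ma<1$, we call all periods admissible. Given a period $w$ and a holomorphic family $z(t)$, set
\[
E=\sum_{i\in S}\frac{w_i}{x-z_i},\qquad F=\sum_{i\in S}\frac{\dot z_iw_i}{x-z_i}.
\]
Comparing principal parts and using \eqref{eq:lauricella} gives
\begin{equation}\label{eq:exact}
\partial_t(EP_S^a)+\partial_x(FP_S^a)=0.
\end{equation}

We will often differentiate integrals whose integrands are singular at the moving points $z_i(t)$. Near such a point we always use the coordinate $y=x-z_i(t)$. A divergence then contributes no boundary term if its flux is $o(1/|y|)$. In \eqref{eq:exact}, this change of coordinate replaces $F$ by $F-\dot z_iE$, which is bounded near $z_i$.

\begin{lemma}\label{lem:periods}
\mbox{}
\begin{enumerate}
\item If $ma\neq1$, the root sum and $m-1$ independent periods are local coordinates on the charts of $\cX_m$. If $ma=1$, then $m-2$ independent admissible periods are local coordinates on the charts of $\cM_m$.
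\item If $ma\leq1$, then $\langle E,E'\rangle=\int_\C E\overline{E'}|P_S|^{2a}\,d^2x$ is constant for admissible $w,w'$.
\item If $ma=1$, the admissible periods identify the universal cover of $\cM_m$ with $\C^{m-2}$, on which the deck group acts cocompactly by isometries.
\item If $ma>1$, the universal cover of $\cM_m$ is a manifold.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider first a polynomial whose only multiple root is $z_1=z_2$. The integral from $z_1$ to $z_2$ is $(z_1-z_2)^{2/p}$ times a symmetric unit, so it is a coordinate normal to the mirror. For the other periods, integrate between the other roots and along a loop from $z_3$ around both $z_1$ and $z_2$. These are holomorphic and symmetric in $z_1,z_2$. On the mirror they span the integrals for the exponents $(2a,a,\ldots,a)$, so they give coordinates there. The remaining points of a chart have codimension $2$, and Hartogs' theorem extends the coordinates over them with nonzero Jacobian. This proves (1).

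For (2), equation \eqref{eq:exact} writes the $t$-derivative of the integrand as a divergence. Its flux is $O(|y|^{2a-1})$ at the roots and $o(1/|x|)$ at infinity. The $\bar t$-derivative is symmetric.

If $ma=1$, then $m=k$ and $\cM_m$ is compact. By (1) and (2) it is a Euclidean orbifold, which gives (3). If $ma>1$, then the homogeneous periods have no common zero, since they are coordinates and the scaling vector field does not vanish. They therefore give $\cM_m$ a complex projective structure. Orbifolds with geometric structures are developable \cite[III.$\mathcal G$.1.13]{BH}, which gives (4).
\end{proof}

\section{The homology of truncated braid groups}\label{sec:homology}

In this section we assume Theorem \ref{thm:aspherical}. The homology of an orbifold means that of its classifying space, so $\HH_*(B_n(p))=\HH_*(\cX_n)$. Set $\omega=1-1/\ell$.

\paragraph{Two classical calculations.}
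The first is due to Fuks and Cohen \cite{Fuks,Cohen}. Let $\F$ have characteristic $q>0$. Then $\bigoplus_{n,i}\HH_i(B_n;\F)$ is a free graded-commutative algebra. It has a generator $x$ of bidegree $(n,i)=(1,0)$, and stabilization is multiplication by $x$. The other generators have the following bidegrees.
\begin{itemize}
\item For $q=2$, polynomial generators in $(2^j,2^j-1)$ for $j\geq1$.
\item For $q$ odd, exterior generators in $(2q^j,2q^j-1)$ for $j\geq0$ and polynomial generators in $(2q^j,2q^j-2)$ for $j\geq1$.
\end{itemize}
It follows that $\HH_i(B_{m+1},B_m;\F)=0$ for $i\leq(1-1/q)m$.

The second concerns $r\geq3$. By \cite{Vassiliev,CCMM},
\begin{equation}\label{eq:bounded}
\HH_i(\Poly_m^{<r}(\C);\F)\cong\bigoplus_{0\leq j\leq m/r}\HH_{i-(2r-3)j}(B_j;\F^\pm).
\end{equation}
Adding a root induces isomorphisms on homology in degrees less than $(2r-3)(\lfloor m/r\rfloor+1)$; see \cite{KY}. For $r=3$ this includes all degrees $i\leq m$.

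\begin{proof}[Proof of Theorem \ref{thm:tame}]
The isotropy groups of $\cX_n$ have order invertible in $\F$. So $\cX_n$ has the homology of its underlying space, and \eqref{eq:bounded} applies. Rationally the terms with $j\geq2$ vanish \cite{Cohen}.
\end{proof}

\paragraph{Stability.}
Let $\C_-$ and $\C_+$ be the open left and right half planes.

\begin{lemma}\label{lem:punctured}
Let $r=2$ if the characteristic of $\F$ divides $p$, and let $r=3$ otherwise. Let $U$ be the complement in $\C$ of a finite subset of $\C_-$. The open embedding
\[
\Poly_m^{<r}(U\cap\C_-)\times\C_+\longrightarrow\Poly_{m+1}^{<r}(U)
\]
has trivial relative $\F$-homology in degrees at most $\omega m$.
\end{lemma}
\begin{proof}
For $U=\C$ this follows from the calculations above. In general, let $Z_m(U)$ be the complement of the image. By duality, we must show that $\HH_c^u(Z_m(U))=0$ for $u\geq2m+2-\omega m$.

Join the punctures to infinity by disjoint rays in $\C_-$. Stratify $Z_m(U)$ by the number $j$ of roots on the rays, counted with multiplicity. For $j\leq m$, the stratum is homeomorphic to the product of $Z_{m-j}(\C)$ with a space of dimension at most $j$. Its compactly supported cohomology vanishes in degrees at least $2m+2-j-\omega(m-j)$, which suffices. The stratum with $j=m+1$ has dimension at most $m+1<2m+2-\omega m$.
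\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stability}]
Fix a field $\F$ and let $r$ be as in Lemma \ref{lem:punctured}. Call a root {\em heavy} if its multiplicity is at least $r$. Stratify $\cX_{n+1}$ by the list $(\nu_1,\ldots,\nu_s)$ of multiplicities of the heavy roots. Each stratum is a complex suborbifold of codimension $c=\sum(\nu_\alpha-1)$. Note that $2c\geq\sum\nu_\alpha$.

Set $m=n-\sum\nu_\alpha$. The stratum fibers over the orbifold of heavy roots. The fiber is the orbifold of the remaining $m+1$ roots in the $s$-punctured plane $U$. By the choice of $r$, the fiber has the $\F$-homology of $\Poly_{m+1}^{<r}(U)$.

Stabilization is induced by the inclusion of the open suborbifold where $n$ roots lie in $\C_-$ and one lies in $\C_+$. If $m\geq0$, then on our stratum it is a homotopy equivalence on bases and the map of Lemma \ref{lem:punctured} on fibers. By the Serre spectral sequence and the Thom isomorphism, the stratum contributes to the relative homology only in degrees greater than $2c+\omega m\geq\omega n$. If $m=-1$, it contributes only in degrees at least $2c\geq n+1$.

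This proves the vanishing over every field. The same stratification shows that the integral homology groups are finitely generated, so the vanishing holds over $\Z$.
\end{proof}

\paragraph{Primes dividing $p$.}
Let $\Conf_n$ be the ordered configuration space of $n$ points in $\C$.

\begin{proof}[Proof of Theorem \ref{thm:wild}]
Here $k=3$. Let $\cX^j\subset\cX_n$ be the open suborbifold with at most $j$ double roots, and set $m=n-2j$. Let $T$ be the Thom space of the standard line bundle over $B\Z/p$. The classifying space of the stratum $\cX^j\setminus\cX^{j-1}$ and the Thom space of its normal bundle are
\[
\Conf_{m+j}\times_{S_m\times S_j}(B\Z/p)^j\qquad\text{and}\qquad(\Conf_{m+j})_+\wedge_{S_m\times S_j}T^{\wedge j}.
\]
We have $\widetilde\HH_*(T;\F)=W$, so $\HH_*(\cX^j,\cX^{j-1};\F)\cong\HH_*(B_{m,j};W^{\otimes j})$.

The Euler class of our line bundle is the periodicity class of $\Z/p$. The zero section $B\Z/p\to T$ is therefore surjective on reduced homology. Over a field it then has a section up to chain homotopy, so the induced map between the two spaces displayed above is also surjective on reduced homology. That map factors through $\HH_*(\cX^j)$. Thus the long exact sequences of the pairs $(\cX^j,\cX^{j-1})$ break into short exact sequences, which gives the first statement.

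The sum of these groups over $n$ is the homology of the space of configurations in $\C$ with labels in $S^0\vee S^2\vee S^3\vee\cdots$. Inverting $x$ gives the second statement, by Segal's theorem \cite{Segal}.

By \cite{Cohen}, this homology is a free graded-commutative algebra whose generators include those listed above for the braid groups. Take $\F=\F_\ell$. For each $j\geq0$ there is a monomial of bidegree $(2\ell j+2,(2\ell-2)j+1)$ that does not involve $x$. So $\dim\HH_i$ increases between $n=2\ell j+1$ and $n+1$ for $i=(2\ell-2)j+1$. This is the least integer greater than $\omega n$. By Theorem \ref{thm:stability} and universal coefficients, the integral relative group is nonzero in this degree.
\end{proof}

\paragraph{The pure subgroups.}
Recall that an $\mathrm{FI}\sharp$-module is a functor on the category of finite sets and partially defined injections.

\begin{proof}[Proof of Theorem \ref{thm:pure}]
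The group $P_n(p)$ is the quotient of the pure braid group by the $(p/2)$-th powers of its standard generators. Adding, forgetting and relabeling strands preserve these relations. The $\mathrm{FI}\sharp$-structure up to homotopy on $\Conf_n$ from \cite[\S6.4]{CEF} therefore makes $\HH_i(P_n(p))$ an $\mathrm{FI}\sharp$-module. By \cite[Theorem 4.1.5]{CEF}, every such module has the stated form, except that $j$ might be unbounded. It remains to show that $\dim\HH_i(P_n(p);\F)=O(n^{2i})$ for every field $\F$.

Stratify the $S_n$-cover of $\cX_n$ by the partition of the labeled roots into equal ones. There are $O(n^{2c})$ strata of codimension $c$. Each is the product of $\Conf_{n-c}$ with the classifying space of one of finitely many finite groups. Since $\dim\HH_j(\Conf_n)=O(n^{2j})$ by \cite{ArnoldPure}, these strata contribute $O(n^{2c+2(i-2c)})$ in degree $i$.
\end{proof}

\section{The Weil--Petersson metric}\label{sec:wp}

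By Lemma \ref{lem:periods}, it remains to prove Theorem \ref{thm:aspherical} when $na>1$. Fix such an $n$, and fix $b<1$ with $a+b>1$ and $na+b>2$. The {\em marked points} are the roots, with weight $a$, and $\infty$, with weight $b$. Let $\cM^\circ\subset\cM_n$ be the locus of distinct roots. The symbols $\lesssim$ and $\asymp$ denote inequalities up to uniform constants.

\subsection{Cone metrics}

Given points of the sphere with weights $a_i\in(0,1)$ of sum greater than $2$, there is a unique metric $e^\varphi|dx|^2$ with
\[
\varphi_{x\bar x}=e^\varphi
\]
such that $u=\varphi+a_i\log|y|^2$ is continuous in a local coordinate $y$ at each point \cite{McOwen,Troyanov}. Write $dA=e^\varphi d^2x$. By the maximum principle, lowering the weights lowers the metric.

\begin{lemma}\label{lem:compare}
Suppose the total weight is at least $2+\epsilon$ and every spherical disc of radius $\epsilon$ carries weight at most $1-\epsilon$. Then the metric is comparable to $\Lambda=\prod\operatorname{dist}(x,z_i)^{-2a_i}$ times the round metric. The constants depend only on $\epsilon$ and the number of points.
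\end{lemma}
\begin{proof}
Use chordal distance and write the metric as $e^u\Lambda$ times the round one. The equation becomes $\Delta u=4e^u\Lambda-C_0$, where $C_0$ is a positive multiple of $\sum a_i-2$. By H\"older's inequality, $\Lambda$ is uniformly bounded in $L^r$ for some $r>1$. Hence $\Delta u_0=C_0(\Lambda/\operatorname{mean}\Lambda-1)$ has a uniformly bounded solution. For a uniform $C$, the functions $u_0+C$ and $u_0-C$ are a supersolution and a subsolution.
\end{proof}

\subsection{Curvature}

Let $z(t)$ be a holomorphic family of distinct roots. As in \cite{ST}, set
\begin{gather*}
V=-e^{-\varphi}\varphi_{t\bar x},\qquad v=\partial_t+V\partial_x,\qquad\mu=V_{\bar x},\qquad\Phi=\bar\mu e^\varphi,\\
f=\varphi_{t\bar t}-|V|^2e^\varphi,\qquad\Pi=e^{-\varphi}f_{\bar x}.
\end{gather*}
The vector field $v$, the function $f$ and the tensors $\mu,\Phi,\Pi$ are unaffected by changes of the coordinate $x$ that depend holomorphically on $t$. Differentiating $\varphi_{x\bar x}=e^\varphi$ gives
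\begin{gather}
v(\varphi)=-V_x,\qquad\Phi=-\partial_{\bar t}\big(\varphi_{xx}-\tfrac12\varphi_x^2\big),\qquad\Phi_{\bar x}=0,\label{eq:first}\\
V_{\bar t}=-\Pi-\overline V\mu,\qquad f-e^{-\varphi}f_{x\bar x}=|\mu|^2.\label{eq:second}
\end{gather}

Near a marked point, use the coordinate $y=x-z_i(t)$ or $y=1/x$. By \cite[\S2]{ST}, the function $u$ is smooth in $t$ with values in $W^{2,r}$ for some $r>1$. So $u$ and its derivatives in $t,\bar t$ are bounded and have Laplacian $O(|y|^{-2a_i})$. Their gradients are therefore $O(1+|y|^{1-2a_i})$, and by rescaled interior estimates their second derivatives lose at most one more power of $|y|$. Since $a<1/2<b$, we obtain the following.
\begin{itemize}
\item In the coordinate $y$, the function $V$ and its derivatives in $t,\bar t$ are $O(|y|^{2a})$ at a root and $O(|y|)$ at $\infty$. In the coordinate $x$ we have $V(z_i)=\dot z_i$.
\item The quadratic differential $\Phi\,dx^2$ has at most simple poles.
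\item The function $f$ is bounded. Hence $f=D|\mu|^2$, where $D=(1-e^{-\varphi}\partial_x\partial_{\bar x})^{-1}$. The operator $D$ is real, symmetric and positive definite, and it has a positive kernel.
\end{itemize}

A covector $\sum r_i\,dz_i$ on $\cM^\circ$ corresponds to a function $\Psi=\sum r_i/(x-z_i)$ that is $O(x^{-3})$. By Stokes' theorem,
\begin{equation}\label{eq:pairing}
\sum r_i\dot z_i=-\frac1\pi\int\Psi\mu\,d^2x.
\end{equation}
The {\em Weil--Petersson metric} is $\|\dot z\|^2=\int|\mu|^2dA$. By \eqref{eq:pairing}, it vanishes exactly on affine motions, and the dual norm of $\Psi$ is $\pi^{-1}(\int|\Psi|^2e^{-\varphi}d^2x)^{1/2}$. By \eqref{eq:first} and \eqref{eq:pairing}, its coefficients are $\pi\,\partial_{\bar z_j}\operatorname{Res}_{z_i}(\varphi_{xx}-\frac12\varphi_x^2)$. Thus it is K\"ahler, as was shown by Takhtajan--Zograf \cite{TZ}.

Call the family {\em normal} if $\nabla_t\dot z=0$ at $t=0$. The residues of $\Phi$ are multiples of the inner products $\langle\partial_{z_i},\dot z\rangle$. So for a normal family, at $t=0$,
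\begin{equation}\label{eq:normal}
\Phi_{\bar t}=0,\qquad\text{and hence}\qquad\mu_t=-\varphi_t\mu=2V_x\mu-(V\mu)_x.
\end{equation}
A geodesic agrees to second order with the real axis of a normal family. Derivatives along it can therefore be computed as $\partial_t+\partial_{\bar t}$.

\begin{proposition}\label{prop:curvature}
We have $R(\dot z,\bar{\dot z},\dot z,\bar{\dot z})=-2\int f|\mu|^2dA$. The sectional curvature of $\cM^\circ$ is nonpositive.
\end{proposition}
\begin{proof}
Take a normal family. At $t=0$, the function $\Phi_{t\bar t}$ has only simple poles, and \eqref{eq:pairing} gives
\[
-R(\dot z,\bar{\dot z},\dot z,\bar{\dot z})=\partial_t\partial_{\bar t}\|\dot z\|^2=\int\Phi\,e^{-\varphi}(\mu e^\varphi)_{t\bar t}\,d^2x.
\]
By \eqref{eq:second} and \eqref{eq:normal},
\[
e^{-\varphi}(\mu e^\varphi)_{t\bar t}=\mu_{t\bar t}+\varphi_t\mu_{\bar t}+\varphi_{t\bar t}\mu=2f\mu+U_{\bar x},\qquad U=V_{t\bar t}+\varphi_tV_{\bar t}-fV.
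\]
Here $U\partial_x=[v,[\partial_{\bar t},v]]$ does not depend on the coordinate. Computing in the coordinate $y$, we see that it vanishes at the marked points. So $\int\Phi U_{\bar x}=0$, which proves the formula.

Polarization now gives the Tromba--Wolpert formula, and we finish as in \cite{WolpertChern}. For two tangent vectors with differentials $\mu$ and $\nu$, put $g=\mu\bar\nu$. The curvature of the real plane they span is a positive multiple of
\[
2\re\int g\,Dg\,dA-\int\bar g\,Dg\,dA-\int|\nu|^2D|\mu|^2\,dA.
\]
Positive definiteness gives $|\int g\,Dg|\leq\int\bar g\,Dg$. Positivity of the kernel and Cauchy--Schwarz give $\int\bar g\,Dg\leq\int|\nu|^2D|\mu|^2$.
\end{proof}

\subsection{Extension over the mirrors}

Call a geodesic {\em generic} if it misses the mirrors.

\begin{proposition}\label{prop:extension}
The Weil--Petersson metric extends to a $C^1$ Riemannian metric on every chart of $\cM_n$. It is locally $\mathrm{CAT}(0)$, and its geodesics are determined by their initial vectors. Every compact geodesic segment is a $C^1$ limit of generic ones.
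\end{proposition}
\begin{proof}
Work near a fixed polynomial. Its distinct roots determine groups $S_\alpha$ of nearby roots, lying in fixed disjoint discs $D_\alpha$. Let $H$ be the matrix of the metric in the chart.

\setcounter{step}{0}
\begin{step}
The matrices $H$ and $H^{-1}$ are bounded.
\end{step}
\noindent
By Lemma \ref{lem:periods}, the centers and periods of the $S_\alpha$ are coordinates on $\cX_n$. In these coordinates a covector is $\Psi=\sum\Psi_\alpha$, where
\[
\Psi_\alpha=E_\alpha+\frac{t_\alpha}{|S_\alpha|}\sum_{i\in S_\alpha}\frac1{x-z_i}.
\]
Its Euclidean norm is comparable to $\sum(|t_\alpha|+\|E_\alpha\|)$. By Lemma \ref{lem:compare}, we have $e^{-\varphi}\asymp|P_{S_\alpha}|^{2a}$ on $D_\alpha$.

By the mean value inequality and Cauchy's formula, both the Euclidean and the Weil--Petersson norm bound $\sup_{\partial D_\alpha}|\Psi_\alpha|$. These suprema bound the $t_\alpha$. They also bound the norms of $\Psi$ outside the discs, of $E_\alpha$ outside $D_\alpha$, and of $\Psi-E_\alpha$ on $D_\alpha$. So the two norms are comparable.

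\begin{step}
The curvature tensor has $L^r$ norm $O(r)$ as $r\to\infty$.
\end{step}
\noindent
Let $\epsilon$ be the least distance between two roots, and take a unit vector. Then $f\geq0$ and $\int f\,dA=1$. By \eqref{eq:second}, the function $f$ is a constant plus a logarithmic potential of $(|\mu|^2-f)\,dA$. The potential of $dA$ is bounded, so integrating against $dA$ shows that the constant is bounded. Hence
\[
f(x)\lesssim1+\int\big|\log\operatorname{dist}(x,\cdot)\big|\,|\mu|^2dA.
\]
The residues of $\Phi$ are $O(\epsilon^{-C})$. So the probability measure $|\mu|^2dA$ gives mass $O(\epsilon^{-C'}\rho^{2a})$ to a disc of radius $\rho$. It follows that $f$, and hence $R$, is $O(1+|\log\epsilon|)$. In the chart, this is bounded by a multiple of $1+|\log(\text{distance to the mirrors})|$.

\begin{step}
The matrix $H$ is $C^1$.
\end{step}
\noindent
This is a removable singularity argument of the kind used in \cite{BandoSiu}. Put $\Gamma=H^{-1}\partial H$. Off the mirrors we have $|\bar\partial\Gamma|\lesssim|R|$ and $\Delta\operatorname{tr}H\geq C^{-1}|\Gamma|^2-C|R|$. Adding a Newtonian potential of $C|R|$ to $\operatorname{tr}H$ gives a bounded subharmonic function, which extends subharmonically over the mirrors. So $\Gamma\in L^2_{\mathrm{loc}}$.

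An $L^2$ solution of a $\bar\partial$-equation remains a solution across a hypersurface. The Calder\'on--Zygmund inequality, whose constant is $O(r)$, now gives $\|\nabla\Gamma\|_{L^r}\lesssim r^2$ on a smaller chart. Thus $H$ lies in $C^1\cap W^{2,r}$. By Morrey's inequality,
\begin{equation}\label{eq:modulus}
|\Gamma(z)-\Gamma(z')|\lesssim r^2(|z-z'|+e^{-r})\qquad\text{for all large }r.
\end{equation}

\begin{step}
The remaining assertions hold.
\end{step}
\noindent
For uniqueness we use Yudovich's argument \cite{Yudovich}. Let $\gamma_1,\gamma_2$ solve the geodesic equation with the same initial data. By \eqref{eq:modulus}, the function $N=r|\gamma_1-\gamma_2|+|\dot\gamma_1-\dot\gamma_2|$ satisfies $\dot N\lesssim rN+r^2e^{-r}$. So $N\lesssim re^{-r+Crt}$, and letting $r\to\infty$ gives $\gamma_1=\gamma_2$ for small $t$. In particular, the geodesic flow is continuous.

Next, mollify the metric. The curvature tensor is a constant-coefficient linear expression in the second derivatives of the metric, plus a continuous function of its $1$-jet. So the mollified metrics have sectional curvature at most $o(1)$. Their Christoffel symbols are uniformly bounded, so $|z|^2$ is strictly convex for all of them on a fixed small ball. This ball has convex boundary and no closed geodesics. By \cite[II.4.16 and II.3.10]{BH}, it is $\mathrm{CAT}(0)$ in the limit. By uniqueness, its metric geodesics are exactly the solutions of the geodesic equation.

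Finally, off the mirrors the flow preserves Liouville measure. A geodesic of bounded speed spends time $\gtrsim\rho$ in the $\rho$-neighborhood of the mirrors before it first hits one. That neighborhood locally has volume $O(\rho^2)$. So almost every geodesic is generic.
\end{proof}

\section{Proof that the orbifold is aspherical}\label{sec:aspherical}

\paragraph{Large clusters.}
A sequence leaves every compact subset of $\cM_n$ only if, along a subsequence, some set $S$ of $m$ roots with $k\leq m<n$ becomes small compared with its distance to the other roots. Let $z_S$ be the mean of $S$, and let $N=n!$. Define $\delta$, $R$ and $Y$ by
\[
\delta^{2N}=\sum_{j=2}^m\Big|\sum_{i\in S}(z_i-z_S)^j\Big|^{2N/j},\qquad
R^{-2N}=\sum_{j=1}^{n-m}\Big|\sum_{i\notin S}(z_i-z_S)^{-j}\Big|^{2N/j},\qquad Y=\log\frac R\delta.
\]
Then $\delta\asymp\max_{i\in S}|z_i-z_S|$ and $R\asymp\min_{i\notin S}|z_i-z_S|$. Where $Y$ is large, $S$ can be followed continuously and $Y$ is a smooth function on the charts of $\cM_n$. Put $d^c=2\im\partial$. The forms $dd^c\log R$ and $dd^c\log\delta$ are also well defined on these charts.

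\begin{definition}
The cluster $S$ is {\em hyperbolic} if $ma>1$ and {\em parabolic} if $ma=1$. In the parabolic case, $w$ denotes the $\C^{m-2}$-valued function given by an orthonormal basis of admissible periods of $S$.
\end{definition}

The next proposition contains all the analysis we need near the boundary. We prove it in \S\ref{sec:estimates}. Its constants depend only on $n,p,b$, and $o(1)$ is uniform as $Y\to\infty$.

\begin{proposition}\label{prop:dynamics}
The following hold where $Y$ is sufficiently large.
\begin{enumerate}
\item We have $\|dY\|\lesssim Y^{3/2}$ and $\|dd^c\log R\|\lesssim1$. In the hyperbolic case $\|dd^c\log\delta\|\lesssim1$, and in the parabolic case $\|dw\|\lesssim Y$.
\item Along a generic geodesic $\gamma$ of speed at most $1$, there are uniformly bounded $C^1$ functions $\kappa^2\geq0$, $q=q_1+iq_2\in\C$ and $Z\in\C^{m-2}$ such that
\[
2\partial Y(\dot\gamma)=Y^{3/2}q+O(Y),\qquad|q|^2+|Z|^2=C_1\kappa^2+o(1),
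\]
\[
\Big|\frac d{dt}(\kappa^2+Y^{-1})\Big|\lesssim\kappa^2+Y^{-1},
\]
where $C_1>0$ is a constant. In the hyperbolic case $Z=0$. In the parabolic case $\sqrt\pi\,\dot w=YZ+O(1)$.
\item Let $d\tau=Y^{1/2}dt$, and let a prime denote $d/d\tau$. Up to errors $o(1)$,
\begin{equation}\label{eq:ode}
(\log Y)'=q_1,\qquad q_1'=-\tfrac32q_2^2-|Z|^2,\qquad q_2'=\tfrac32q_1q_2,\qquad Z'=(q_1+2iq_2)Z.
\end{equation}
\end{enumerate}
\end{proposition}

\paragraph{Geodesics do not escape.}
Let $\tM$ be the universal cover of $\cM_n$. It is a manifold by Lemma \ref{lem:periods}.

\begin{lemma}\label{lem:escape}
Let $G\colon[0,1)\times[0,T]\to\tM$ be Lipschitz. Assume that each $G(s,\cdot)$ is a geodesic, and that $G(s,0)$ and $G(s,T)$ converge as $s\to1$. Then the image of $G$ in $\cM_n$ is relatively compact.
\end{lemma}
\begin{proof}
Rescale time so that all speeds are at most $1$. Suppose the conclusion fails. Let $t_*$ be the least limit of times $t_j$ for which some sequence $G(s_j,t_j)$ leaves all compact subsets of $\cM_n$. Each of these points has a cluster with $Y\to\infty$.

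By Proposition \ref{prop:dynamics}(1), the function $\lambda=Y^{-1/2}$ is Lipschitz. So for large $j$ these clusters persist over a fixed rectangle $[s_0,1)\times J$, where $J$ is a neighborhood of $t_*$. There are only finitely many clusters on this rectangle. One of them therefore satisfies $\lambda(G(s,t_*))\to0$ as $s\to1$. In particular, $0<t_*<T$.

Choose $s_j\to1$ and generic geodesics $\gamma_j$ that are $C^1$ close to $G(s_j,\cdot)$. We take them so close that the values of $Y$, and the integrals and lengths considered below, differ by $o(1)$.

\setcounter{claim}{0}
\begin{claim}
After passing to a subsequence, there are $t_1<t_*<t_2$, numbers $Y_j\to\infty$ and origins for $\tau$ with the following properties. On $\gamma_j|_{[t_1,t_2]}$, the function $y=Y/Y_j$ decays exponentially in $|\tau|$, uniformly in $j$. The functions $(y,q,Z)$ converge locally uniformly on $\mathbb R$ to an exact solution of \eqref{eq:ode} with
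\[
y(0)=1,\qquad q(0)=i\beta\in i\mathbb R,\qquad Z(0)=Z_0,\qquad\beta^2+|Z_0|^2>0.
\]
Also, $Y$ is bounded on the paths $G(\cdot,t_1)$ and $G(\cdot,t_2)$.
\end{claim}
\begin{proof}[Proof of claim]
By minimality of $t_*$, the function $Y$ stays bounded at any fixed earlier time in $J$. Gronwall's inequality then bounds $\kappa^2+Y^{-1}$ below along all the $\gamma_j|_J$. Shrinking the rectangle to $[s_0,1)\times[t_1,t_2]$ makes $Y$ as large as we like. So for some $\eta\in(0,1)$ we may assume that $|q|^2+|Z|^2\geq4\eta^2$ and that the errors in \eqref{eq:ode} are less than $\eta^2/2$.

Then $q_1'\leq-2\eta^2$ whenever $|q_1|\leq\eta$. Thus $[t_1,t_2]$ splits into three consecutive intervals, possibly empty, on which $q_1>\eta$, $|q_1|\leq\eta$ and $q_1<-\eta$. Since $\dot\lambda=-\frac12(\log Y)'$, the function $\lambda$ decreases at speed at least $\eta/4$ on the first and increases at that speed or more on the third. The middle interval has bounded $\tau$-length, so $Y$ varies there by a bounded factor.

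We have $\lambda>0$ and $\lambda(\gamma_j(t_*))\to0$. So the first interval ends before $t_*+o(1)$ and the third begins after $t_*-o(1)$. The middle one contains the minimum of $\lambda$, so its $t$-length tends to zero. Hence it shrinks to $t_*$, and $\lambda$ is bounded below at $t_1$ and $t_2$. Put $\tau=0$ at the zero of $q_1$, and let $Y_j$ be the value of $Y$ there. The claim now follows from the Arzel\`a--Ascoli theorem.
\end{proof}

The limiting solution has $y$ even in $\tau$ and decreasing for $\tau>0$. With $u=\int_0^\tau y^{3/2}d\tau$, it satisfies
\[
q_2=\beta y^{3/2},\qquad Z=Z_0\,y\,e^{2i\beta u},\qquad q_1^2=\beta^2(1-y^3)+|Z_0|^2(1-y^2).
\]
So $u$ ranges over an interval $(-u_*,u_*)$ with
\begin{equation}\label{eq:angle}
2|\beta|u_*\leq2\int_0^1\frac{y^{1/2}\,dy}{\sqrt{1-y^3}}=\frac{2\pi}3<\pi.
\end{equation}

\begin{claim}
We have $Z_0=0$.
\end{claim}
\begin{proof}[Proof of claim]
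We may assume that $S$ is parabolic. The function $w$ is single-valued on the rectangle. It is bounded on the sides $t=t_1$ and $t=t_2$, since $\|dw\|\lesssim Y$. So its change along $\gamma_j$ is bounded. By dominated convergence, that change equals
\[
\sqrt{Y_j/\pi}\,\Big(Z_0\int_{-u_*}^{u_*}e^{2i\beta u}du+o(1)\Big).
\]
The integral is nonzero by \eqref{eq:angle}.
\end{proof}

\begin{claim}
We have $\beta=0$.
\end{claim}
\begin{proof}[Proof of claim]
Dominated convergence gives
\[
\int_{\gamma_j}d^cY=Y_j\Big(\beta\int y^{5/2}d\tau+o(1)\Big).
\]
Apply Stokes' theorem to $G$ on $[s_0,s_j]\times[t_1,t_2]$. The other three sides contribute $O(1)$. Since $G$ is Lipschitz, so does $dd^c\log R$, and in the hyperbolic case so does $dd^c\log\delta$.

In the parabolic case, Lemma \ref{lem:periods}(3) shows that $dd^c\log\delta$ is the pullback under $w$ of a bounded closed form on $\C^{m-2}$. Its integral can be computed on the cone over the boundary curve. It is thus bounded by a multiple of the square of the length of that curve. Since $Z_0=0$, this length is $o(Y_j^{1/2})$. In both cases $\int_{\gamma_j}d^cY=o(Y_j)$.
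\end{proof}

The three claims contradict each other.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:aspherical}]
We follow the proof of the Cartan--Hadamard theorem. By Proposition \ref{prop:extension}, the exponential map at a point of $\tM$ is continuous on an open star-shaped domain $\Omega$. For nearby $X,X'\in\Omega$, the distance between $\exp(tX)$ and $\exp(tX')$ is convex in $t$. Hence
\[
t\,\|X-X'\|\leq\operatorname{dist}(\exp tX,\exp tX')\leq t\operatorname{dist}(\exp X,\exp X')\qquad(0\leq t\leq1).
\]
By invariance of domain, $\exp$ is a local homeomorphism.

Suppose a Lipschitz path $[0,1]\to\tM$ has a lift $X(s)\in\Omega$ for $s<1$. By the inequalities above, $X(s)$ has a limit $X(1)$, and $G(s,t)=\exp(tX(s))$ is Lipschitz. By Lemma \ref{lem:escape}, the image of $G$ lies in the preimage of a compact subset of $\cM_n$. That preimage is complete, so $G$ extends continuously to $s=1$. Therefore $X(1)\in\Omega$.

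So all Lipschitz paths lift. Lifting the radii of small convex balls shows that $\exp$ is a covering map. It is thus a homeomorphism, and $\tM$ is contractible.
\end{proof}

\section{Geodesics near a large cluster}\label{sec:estimates}

We now prove Proposition \ref{prop:dynamics}. It suffices to work on $\cM^\circ$, since the bounds in its first part extend by continuity.

\subsection{The shape of the surface}

Keep one root of $S$ at $0$, and scale so that $\delta=1$ at the instant under consideration. Put $\xi=\log x=\sigma+i\theta$. Fix a large constant $\sigma_0$. The annulus $A=\{\sigma_0\leq\sigma\leq Y-\sigma_0\}$ then stays a definite distance from the marked points. Its complement consists of an {\em inner disc} and an {\em outer disc}. Write the metric as $e^h|d\xi|^2$.

Set $L=Y^{1/4}$, and call $\{L/2\leq\sigma\leq Y-L/2\}$ the {\em middle}. A quantity is {\em negligible} if it is $O(Y^{-j})$ for every $j$. Define $K$, $d$ and $M$ as follows.
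\[
\begin{array}{l|ccc}
&K&d(\sigma)&M(s)\\\hline
\text{hyperbolic}&1&\min(\sigma,Y-\sigma)&2\pi^{-2}\sin^2(\pi s)\\
\text{parabolic}&Y&Y-\sigma&8\pi^{-2}\cos^2(\pi s/2)
\end{array}
\]
Let $\overline M=\int_0^1M$. In both cases $\int_0^1M^2=\frac32\overline M^2$. In the parabolic case $M(0)=2\overline M$.

\begin{lemma}\label{lem:shape}
\mbox{}
\begin{enumerate}
\item On $A$ we have $e^{-h}\asymp d^2$. On the middle, $e^{-h}=Y^2(M(\sigma/Y)+o(1))$ and $\nabla h=o(1)$.
\item For some $\epsilon>0$, we have $e^\varphi\gtrsim K^{-2}|x-z_i|^{-2\epsilon}$ on the inner disc for all $i\in S$. In the coordinate $e^Y/x$, the same bound holds at the marked points of the outer disc, with $1$ in place of $K$.
\item In the parabolic case, let $g=\varphi+a\log|P_S|^2$, and let $\varrho(x)$ be the distance to the nearest root. Then $e^{-g}=Y^2(M(0)+o(1))$ for $\sigma\leq2L$. Moreover, $|xg_x|\lesssim\sigma Y^{-2}$ for $\sigma_0\leq\sigma\leq2L$, and $|P_S|^a|g_x|\lesssim Y^{-2}\varrho^{a/(m-1)}$ on the inner disc.
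\end{enumerate}
\end{lemma}
\begin{proof}
Lower the total weight of $S$ to slightly less than $1$. Keep the weights of $\infty$ and of a nearest root outside $S$, and make all other weights tiny. Since $a+b>1$, Lemma \ref{lem:compare} applies in the coordinate $e^Y/x$. This gives (2) on the outer disc. The Ahlfors--Schwarz lemma gives an upper bound on $A$, so $h=O(1)$ on the outer boundary of $A$.

Suppose $S$ is hyperbolic. Since $\delta=1$, it splits into two groups a definite distance apart. Lower the weight of each group, and the total weight outside $S$, to slightly less than $1$ wherever it is at least $1$. The total remains greater than $2$. So Lemma \ref{lem:compare} gives (2) on the inner disc, and $h=O(1)$ on the inner boundary of $A$. The radial solutions of $\Delta h=4e^h$ include
\begin{equation}\label{eq:radial}
e^h=\frac{\nu^2}{2\cos^2\nu(\sigma-\sigma_*)}.
\end{equation}
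By the maximum principle, $h$ lies between two of these whose poles are at $O(1)$ and $Y+O(1)$. This gives the estimates for $e^{-h}$. On a unit disc in the middle, both the oscillation of $h$ and $\Delta h$ are $o(1)$, so $\nabla h=o(1)$.

Now suppose $S$ is parabolic. The metric $|P_S|^{-2a}|dx|^2$ is flat with a cylindrical end, on which the flat coordinate is $\xi+O(e^{-\sigma})$. With respect to it, $g$ is a continuous solution of $\Delta g=4e^g$, and $g=h+O(e^{-\sigma})$ on $A$. In the flat coordinate, take the solution \eqref{eq:radial} with $\sigma_*=\sigma_0$ and a pole at $Y-\sigma_0$, and extend it by a constant over the inner disc. This is a supersolution, so $e^g\lesssim Y^{-2}$ for $\sigma\leq Y/2$. We insert this into
\[
g_x=\frac1\pi\int\frac{dA(x')}{x-x'}-a\sum_{j\notin S}\frac1{x-z_j}
\]
and obtain the bound on $xg_x$. In particular, the normal derivative of $g$ on the inner boundary of $A$ is $O(Y^{-2})$. Apply the maximum principle with this Neumann condition and the Dirichlet condition on the outer boundary. It traps $g$ between two solutions \eqref{eq:radial} with $\sigma_*=O(1)$ and a pole at $Y+O(1)$. This proves (1). On the inner disc, $g$ differs from the harmonic extension of its boundary values by $O(Y^{-2})$. This proves (2) and the formula for $e^{-g}$.

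For the last bound, note that $|P_S|^{-2a}\lesssim\sum_j\prod_{i\neq j}|x-z_i|^{-2a}$, because $\delta=1$. Also, $2a(m-1)=2-2a$. H\"older's inequality gives
\[
\int\frac{\prod_{i\neq j}|x'-z_i|^{-2a}}{|x-x'|}\,d^2x'\leq\prod_{i\neq j}\Big(\int\frac{|x'-z_i|^{2a-2}}{|x-x'|}\,d^2x'\Big)^{\frac1{m-1}}\lesssim\prod_{i\neq j}|x-z_i|^{\frac{2a-1}{m-1}}.
\]
Since $a+\frac{2a-1}{m-1}=\frac a{m-1}$, the bound follows from the formula for $g_x$.
\end{proof}

\subsection{Velocities}

Fix a tangent vector of norm at most $1$. A hat denotes a quantity written in the coordinate $\xi$, so $\hV=V/x$, $\hmu=\mu\bar x/x$ and $\hat\Phi=x^2\Phi$. Let $\bar c$ be the constant Laurent coefficient of $\hat\Phi$ on $A$. Lemma \ref{lem:shape}(1) and Cauchy's estimates give
\begin{equation}\label{eq:laurent}
|c|\lesssim Y^{-3/2},\qquad\hmu=e^{-h}\big(c+O(K^{-1}e^{-\sigma}+e^{\sigma-Y})\big),\qquad|\hmu|\lesssim Y^{1/2}+Ke^{-\sigma/2}.
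\end{equation}
On the middle, the error term is negligible, together with its derivatives. By Lemma \ref{lem:shape}(2) and Cauchy--Schwarz,
\begin{equation}\label{eq:lone}
\int_{\sigma<\sigma_0}\frac{|\mu|}{|x-z_i|}\,d^2x\lesssim K\qquad(i\in S),
\end{equation}
and the corresponding integrals over the outer disc are $O(1)$.

The vector field $V$ vanishes at $0$ and $\infty$ and satisfies $V_{\bar x}=\mu$. Therefore
\[
\hV(\xi)=\text{const}+\frac1\pi\int\hmu(\xi')\Big(\frac1{e^{\xi-\xi'}-1}+\mathbf1_{\re\xi'>\sigma_0}\Big)d^2\xi'.
\]
Rescale the family so that the constant vanishes at the given instant. Put $\alpha=\pi^{-1}\int_A\hmu\,d^2\xi$. Inserting \eqref{eq:laurent} and \eqref{eq:lone} gives
\begin{equation}\label{eq:roots}
\dot z_i=O(K)\quad(i\in S),\qquad e^Y\partial_t(z_j^{-1})=-\alpha\,e^Yz_j^{-1}+O(1)\quad(j\notin S).
\end{equation}
It also gives
\begin{equation}\label{eq:velocity}
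|\hV|\lesssim K+\sigma Y^{1/2}\quad\text{for }\sigma_0+1\leq\sigma\leq Y-\sigma_0-1,\qquad\hV-\operatorname{mean}_\theta\hV=O(Y^{1/2})\quad\text{on the middle}.
\end{equation}

The functions $\delta$ and $R^{-1}$ are smooth and homogeneous in the vectors $(z_i-z_S)_{i\in S}$ and $((z_j-z_S)^{-1})_{j\notin S}$. So \eqref{eq:roots} gives
\begin{equation}\label{eq:dY}
2\partial Y(\dot z)=\alpha+O(K)=O(Y^{3/2}).
\end{equation}
It also shows that the projective classes of these two vectors move at speeds $O(K)$ and $O(1)$. The forms $dd^c\log\delta$ and $dd^c\log R$ are pulled back from smooth forms on these projective spaces, so they are $O(K^2)$ and $O(1)$. In the parabolic case, let $E$ and $F$ be the vectors of functions attached to $w$. Then $|E|\lesssim|x|^{-3}$ for $\sigma\geq\sigma_0$, so \eqref{eq:pairing} and Lemma \ref{lem:shape} give $|\dot w|\leq\int|E\mu|\lesssim Y$. This proves Proposition \ref{prop:dynamics}(1).

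\subsection{The equations of motion}

Fix a smooth increasing function $\Theta$ that is $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. Put
\[
\chi_1=\Theta(\sigma-\log\delta-L),\qquad\chi_2=\Theta(\log R-L-\sigma),\qquad\chi=\chi_1\chi_2.
\]
The derivatives of $\chi_1$ and $\chi_2$ are supported in bands of unit width, the {\em inner} and {\em outer bands}. Let $\psi=\chi$ in the hyperbolic case and $\psi=\chi_2$ in the parabolic case. Define
\[
\kappa^2=\int\psi|\mu|^2dA,\qquad\vartheta=\frac1\pi\int\chi\hmu\,d^2\xi,\qquad q=Y^{-3/2}\vartheta.
\]
In the parabolic case, also define
\[
\cE=\int(1-\chi_1)|\mu|^2dA,\qquad I=-\frac1\pi\int(1-\chi_1)E\mu\,d^2x,\qquad Z=\sqrt\pi\,I/Y.
\]
In the hyperbolic case these three quantities are zero. None of the six depends on the scaling of the family.

By \eqref{eq:laurent} we have $\alpha-\vartheta=O(Y)$, so \eqref{eq:dY} gives $2\partial Y(\dot z)=Y^{3/2}q+O(Y)$. By \eqref{eq:pairing}, the difference $I-\dot w$ is negligible. Up to negligible terms,
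\begin{equation}\label{eq:theta}
\vartheta=2cY^3(\overline M+o(1)),\qquad\kappa^2=\cE+2\pi|c|^2Y^3(\overline M+o(1)).
\end{equation}
By \eqref{eq:second}, the function $f_x$ is the Cauchy transform of a measure of bounded mass. Hence
\begin{equation}\label{eq:gradf}
\int|\nabla f|\,d^2\xi\lesssim1\qquad\text{on every band of unit width.}
\end{equation}

From now on, a dot denotes the derivative along a generic geodesic. By \eqref{eq:roots} and \eqref{eq:velocity}, both $\dot\chi$ and $\hV$ are $O(Y)$ on the inner band and $O(Y^{3/2})$ on the outer band.

\setcounter{claim}{0}
\begin{claim}
We have $|\frac d{dt}(\kappa^2+Y^{-1})|\lesssim\kappa^2+Y^{-1}$.
\end{claim}
\begin{proof}[Proof of claim]
By \eqref{eq:normal}, the energy density $\Phi\mu$ satisfies $(\Phi\mu)_{\bar t}=(\Phi V_{\bar t})_{\bar x}$. The flux is $o(1/|y|)$ at the roots. So by \eqref{eq:second},
\[
\frac d{dt}\kappa^2=\int\dot\psi\,\hat\Phi\hmu\,d^2\xi+2\re\int\psi_{\bar\xi}\,\hat\Phi\,\big(\hat\Pi+\overline{\hV}\hmu\big)\,d^2\xi.
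\]
On the bands where $\psi$ varies, we have $d\asymp L$. There $|\hat\Phi|\lesssim Y^{-3/2}$ and $|\hmu|\lesssim Y^{-1}$, while $\int|\hat\Pi|\lesssim Y^{1/2}$ by \eqref{eq:gradf}. So every term is $O(Y^{-1})$. Finally, \eqref{eq:theta} gives $|\dot Y|\lesssim\kappa Y^{3/2}+Y$, so $|\frac d{dt}Y^{-1}|\lesssim\kappa Y^{-1/2}+Y^{-1}$.
\end{proof}

\begin{claim}
We have $\dot\vartheta=\frac32\vartheta^2/Y-\pi^{-1}M(0)Y^2\cE+o(Y^2)$.
\end{claim}
\begin{proof}[Proof of claim]
Apply \eqref{eq:second} and \eqref{eq:normal} in the coordinate $\xi$ and integrate by parts. This gives
\[
\pi\dot\vartheta=\int\big(\dot\chi+\hV\chi_\xi+\overline{\hV}\chi_{\bar\xi}\big)\hmu+2\int\chi\hV_\xi\hmu+\int\chi_{\bar\xi}\,e^{-h}f_{\bar\xi}.
\]
The first term is $O(Y^{3/2})$.

In the second term, write $\hV_\xi=\hmu-i\hV_\theta$. On the middle we have $\hmu_\theta=o(Y^{1/2})$. Integrating by parts in $\theta$ and using \eqref{eq:velocity} gives $\int\chi\hV_\theta\hmu=o(Y^2)$. What remains is
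\[
2\int\chi\hmu^2=4\pi c^2Y^5\int_0^1M^2+o(Y^2)=\frac{3\pi}2\,\frac{\vartheta^2}Y+o(Y^2).
\]

In the third term, a band with $d\asymp L$ contributes $O(L^2)$ by \eqref{eq:gradf}. This leaves the inner band in the parabolic case. There $e^{-h}=Y^2(M(0)+o(1))$. By \eqref{eq:gradf} and \eqref{eq:second}, its contribution is
\[
M(0)Y^2\int(1-\chi_1)(f-|\mu|^2)\,dA+o(Y^2).
\]
It remains to show that $\int(1-\chi_1)f\,dA=o(1)$. Since $f\geq0$ and $\int f\,dA\leq1$, the mean of $f$ on some circle near the outer boundary of $A$ is $O(1)$. By \eqref{eq:gradf}, its mean on every circle in $A$ is $O(Y)$. So $A$ contributes $O(L/Y)$. On the inner disc, $f$ differs from its boundary mean by a logarithmic potential of bounded mass. There $dA\lesssim Y^{-2}|P_S|^{-2a}d^2x$, and $|P_S|^{-2a}$ is bounded in $L^r$ for some $r>1$. So the inner disc contributes $O(1/Y)$.
\end{proof}

The last two claims concern the parabolic case.

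\begin{claim}
We have $|Z|^2=\pi^{-1}M(0)\cE+o(1)$.
\end{claim}
\begin{proof}[Proof of claim]
Let $r_i$ be the residues of $\Phi$ at the roots in $S$. The Laurent expansion on $A$ gives $\sum r_i=O(e^{-Y})$ and $\sum r_iz_i=\bar c$. It also shows that $\Phi-\sum r_i/(x-z_i)=O(e^{-2Y})$ for $\sigma\leq2L$.

Since $\delta=1$, we can change the $r_i$ by $O(Y^{-3/2})$ so that both sums vanish. The result is the function $E_0$ of an admissible period. By Lemma \ref{lem:shape}(3),
\[
\int(1-\chi_1)|\Phi-E_0|^2e^{-\varphi}d^2x\lesssim L/Y.
\]
Hence $\cE=M(0)Y^2\|E_0\|^2+o(1)$ and $I=-\pi^{-1}M(0)Y^2\langle E,E_0\rangle+o(Y)$. The components of $E$ form an orthonormal basis, so the claim follows.
\end{proof}

\begin{claim}
We have $\dot I=2\vartheta I/Y+o(Y^{3/2})$.
\end{claim}
\begin{proof}[Proof of claim]
Put $B=v(g)$. This function is bounded near the roots in $S$ and satisfies $B_{\bar x}=\mu g_x$. We first show that
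\begin{equation}\label{eq:B}
B=-\vartheta/Y+o(Y^{1/2})\qquad\text{for }\sigma\leq L+1.
\end{equation}
The function $|\Phi|^2|P_S|^{2a}$ is subharmonic away from the roots. So the mean value inequality gives $|\mu|\lesssim Y|P_S|^a/\varrho$ on the inner disc. By Lemma \ref{lem:shape}(3), we get $|\mu g_x|\lesssim Y^{-1}\varrho^{-1+a/(m-1)}$ there. For $\sigma_0\leq\sigma\leq2L$ we get $|\mu\,xg_x|\lesssim L/Y$. The Cauchy transform of $\mu g_x$ over the disc $\sigma\leq2L$ is therefore $O(1)$.

On the middle, \eqref{eq:first} shows that $B+\hV_\xi$ is negligible. By \eqref{eq:velocity} and interior estimates, $B=O(Y^2)$ on the circle $\sigma=2L$. So the holomorphic part of $B$ is constant on $\sigma\leq L+1$, up to a negligible error. To find the constant, average over the circle $\sigma=L$. There $\hV_\xi$ and $\hmu$ have the same mean, and $\hmu=\vartheta/Y+o(Y^{1/2})$ by \eqref{eq:theta}. This proves \eqref{eq:B}.

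Next, write $E\mu=(EP_S^a)\,\overline{\Phi P_S^a}\,e^{-g}$. By \eqref{eq:normal}, the middle factor is killed by $\partial_t$ and $\partial_x$. So \eqref{eq:exact} gives $(E\mu)_t+(F\mu)_x=-\mu(g_tE+g_xF)$. Rewriting this with $B$, we obtain
\[
(E\mu)_t=-2BE\mu-(F\mu)_x-\big(B(F-VE)\big)_{\bar x},\qquad(E\mu)_{\bar t}=(EV_{\bar t})_{\bar x}.
\]
In the moving coordinate at a root, all the fluxes are $O(|y|^{2a-1})$. We may therefore integrate against $1-\chi_1$, and the only other terms are supported on the inner band.

There, every term containing $E$ is negligible. To estimate $F$, note that $F-VE$ is $o(1/|y|)$ at the roots and has $\bar\partial$-derivative $-\mu E$. The Cauchy--Pompeiu formula on the disc $\sigma\leq\sigma_0+1$ gives $F=O(Y)$ on the circle $\sigma=\sigma_0+2$. Since $xF\to\dot w$ at infinity, $xF-\dot w$ is negligible on the inner band. So up to negligible terms,
\[
\pi\dot I=2\int(1-\chi_1)BE\mu\,d^2x+\frac{\dot w}2\int\partial_\sigma\chi_1\,(\hmu+B)\,d^2\xi.
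\]
Recall that $|\dot w|\leq\int|E\mu|\lesssim Y$. By \eqref{eq:B}, the second term is $o(Y^{3/2})$ and the first is $2\pi\vartheta I/Y+o(Y^{3/2})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dynamics}]
Part (1) was proved above. Claim 3 and \eqref{eq:theta} give $|q|^2+|Z|^2=2\pi^{-1}\overline M\kappa^2+o(1)$. Together with Claim 1, this completes part (2).

Since $\dot Y=Y^{3/2}q_1+O(Y)$, we have $(\log Y)'=q_1+o(1)$. Claims 2--4 now give
\[
q'=\tfrac32q^2-|Z|^2-\tfrac32q_1q+o(1),\qquad Z'=(2q-q_1)Z+o(1).
\]
These are the equations \eqref{eq:ode}.
\end{proof}

\end{document}
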